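\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defn*}{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\textbf{Remark}}

\newcommand{\CD}{\text{\rm CD}}
\newcommand{\CDD}{\text{\rm CDD}}
\newcommand{\Ric}{\text{\rm Ric}}
\newcommand{\Var}{\text{\rm Var}}
\newcommand{\tr}{\text{\rm tr}}
\newcommand{\Id}{\text{\rm Id}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\av}[1]{\left\langle #1 \right\rangle_{\nu}}

\numberwithin{equation}{section}

\begin{document}

\title{Bochner's theorem modulo $p$: near-linear bounds on the fundamental group under a Curvature-Dimension condition}
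\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed $n$-dimensional Riemannian manifold $M$ of non-negative Ricci curvature satisfies $\dim H^1(M;\F_p) \leq C n \log n$ for every prime $p$, and that every subgroup of $\pi_1(M)$ is generated by at most $C n \log n$ elements, with $C$ a universal constant. The flat torus shows that both bounds are optimal up to the logarithm, which may be dropped from the first when $p \geq n$. The best explicit bound previously known to us is $n^{n^{20n}}$, and is exponential in $n$ even under non-negative sectional curvature. The results also hold under almost non-negative Ricci curvature, and for weighted manifolds satisfying the Curvature-Dimension condition $\CD(0,N)$ with any $N \in [n,\infty]$. Only the topological dimension $n$ enters the bounds. The proof compares the Fisher information of the heat kernel on $M$ and on a covering of exponent $p$.
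\end{abstract}

\section{Introduction}

Throughout, $(M^n,g)$ is a closed connected smooth Riemannian manifold of dimension $n \geq 2$, and $\mu = \Psi \cdot vol_g$ is a measure on $M$ with a smooth positive density.

\begin{defn*}[Generalized Ricci Tensor]
For $N \in (-\infty,\infty]$, set:
\[
\Ric_{g,\mu,N} := \Ric_g - \nabla_g^2 \log \Psi - \frac{1}{N-n} \, d \log \Psi \otimes d \log \Psi .
\]
The last term is omitted when $N=\infty$, and the value $N=n$ is allowed only for constant $\Psi$.
\end{defn*}

\begin{defn*}[Curvature-Dimension and Curvature-Dimension-Diameter conditions]
The condition $\CD(\rho,N)$ means that $\Ric_{g,\mu,N} \geq \rho g$. The condition $\CDD(\rho,N,D)$ requires in addition that the diameter be at most $D$.
\end{defn*}

These notions go back to Lichnerowicz \cite{Lich} and Bakry--\'Emery \cite{BE}. A basic problem in the subject is to determine which consequences of a Ricci lower bound remain, and with which constants, when $N$ is no longer a finite upper bound on the dimension. For isoperimetry and concentration this was studied by E.~Milman \cite{Milman}, who went as far as $N<1$ and pointed to the topological results of Wylie \cite{Wylie} as a direction for further work. We take up the oldest topological consequence, the bound on first cohomology. Our answer is new already for constant density.

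Bochner \cite{Bochner} proved that $\Ric_g \geq 0$ implies $\dim H^1(M;\Real) \leq n$. Gromov \cite{GromovBook} and Gallot \cite{Gallot} extended this to almost non-negative Ricci curvature, and the weighted version follows from the work of Lichnerowicz (see \cite{WW}). Real coefficients say nothing about a finite fundamental group, and hence nothing about the case $\rho>0$. Torsion has proved much harder to control, since classes in $H^1(M;\F_p)$ have no harmonic representatives.

Under non-negative \emph{sectional} curvature, Gromov's short basis argument \cite{GromovFlat} bounds the number of generators of $\pi_1(M)$ by an exponential function of $n$. For Ricci curvature, the existence of a bound depending only on $n$ is a theorem of Kapovitch and Wilking \cite{KW}, part of their generalized Margulis lemma. Their proof is by contradiction, uses the Cheeger--Colding theory of limit spaces, and gives no constant. G.~Xu \cite{Xu} made it quantitative, obtaining $n^{n^{20n}}$ generators. See \cite{CMS} for recent Margulis lemmas in synthetic settings. We are not aware of better bounds for $\dim H^1(M;\F_p)$, valid for all $p$, than those which these results imply.

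\subsection{First Cohomology Modulo $p$}

\begin{thm}[Bochner's theorem modulo $p$] \label{thm:main}
There is a universal constant $C_0$ with the following property. Let $p$ be a prime, and let $(M^n,g,\mu)$ satisfy $\CDD(\rho,N,D)$ with $N \in [n,\infty]$, $D<\infty$ and
\[
\rho D^2 \geq - \frac{1}{2} (C_0 n p)^{-12} .
\]
Then:
\[
\dim H^1(M;\F_p) \leq 270 \, n \, \frac{\log (C_0 n p)}{\log p} .
\]
In particular, under $\CD(0,N)$ this dimension is at most $C n \log n$ for all $p$, and at most $C n$ for $p \geq n$, where $C$ is universal.
\end{thm}

The constants are effective, and we have not tried to optimize them. The flat torus has $\dim H^1(M;\F_p) = n$, and products of round lens spaces show that a linear term is needed in positive Ricci curvature too.

\begin{rem} \label{rem:negative}
If $N<n$ and $\abs{\nabla \log \Psi} \leq B$, then $\CD(\rho,N)$ implies $\CD(\rho - \frac{B^2}{n-N},\infty)$. Theorem \ref{thm:main} therefore applies in the negative range of \cite{Milman}, with $\rho$ replaced by $\rho - \frac{B^2}{n-N}$. We do not know how to remove the dependence on $B$; see Subsection \ref{subsec:negative}.
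\end{rem}

\subsection{Number of Generators}

We say that $M$ has \emph{almost non-negative Ricci curvature} if for each $\eps>0$ it carries a metric with $\text{diam} \leq 1$ and $\Ric \geq -\eps$.

\begin{thm}[Near-linear generation] \label{thm:generators}
Assume that $M^n$ carries a $\CD(0,N)$ structure for some $N \in [n,\infty]$, or that it has almost non-negative Ricci curvature. Then every subgroup of $\pi_1(M)$ is generated by at most $C n \log n$ elements, where $C$ is universal.
\end{thm}

As far as we know, this improves the known bounds for non-negative sectional curvature as well. The deduction of Theorem \ref{thm:generators} from Theorem \ref{thm:main} uses a result of Guralnick and Lucchini which depends on the classification of finite simple groups. Theorem \ref{thm:main} uses neither this nor any theory of limit spaces.

\subsection{Method of Proof}

Let $\hat M \to M$ be a covering with deck group $G = \F_p^m$. The Fisher information of the heat kernel at time $t$, suitably normalized, has trace $a_t$ on $\hat M$ and $\bar a_t$ on $M$. These traces lie in $[0,n]$ and decrease with $t$. They count the directions in which the starting point of a Brownian path can be detected from its endpoint. On average, the entropy $\log \abs{G}$ of the covering is the integral of $(a_t - \bar a_t)/2$ with respect to $\log t$ (Section \ref{sec:Fisher}).

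The main step is Proposition \ref{prop:descend}. It says that every direction detected on $\hat M$ at time $t$ is detected on $M$ at time $t/(np)^{C}$. This is where the exponent of $G$ matters: a function transforming by a character of $G$ can be recovered locally from its $p$-th power, away from its zeros. The integral of $a_t - \bar a_t$ then telescopes to $C n \log(np)$, apart from a small error at each scale. There is no bound on the number of scales, so these errors cannot simply be added. In Section \ref{sec:proof} we remove them by repeatedly passing to a point at which both the number of directions and the entropy can be rounded to integers.

The idea of counting directions while descending in scale at well-chosen points is due to Kapovitch and Wilking \cite{KW}. Bounding heat-kernel entropy by the topological dimension, one direction at a time, is familiar from Bamler's work on Ricci flow \cite{Bamler}. The use of small entropy increments in Proposition \ref{prop:round} is in the spirit of Kaimanovich--Vershik \cite{KV}. The material of Section \ref{sec:Fisher} follows quickly from the Bakry--\'Emery calculus, and we claim no novelty for it.

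\section{The Fisher Information of the Heat Kernel} \label{sec:Fisher}

In this section and the next, $(\hat M^n,g,\mu)$ is closed and connected, $\mu$ is a probability measure, and $\CD(-K,\infty)$ holds for some $K \geq 0$. A finite group $G$ acts freely on $\hat M$ by $\mu$-preserving isometries, and $\ell := \log \abs{G}$. \emph{All times are assumed to be at most $1/(2K)$.}

The letter $C$ denotes universal constants, which do not depend on $C_0$. For probability measures we write $\norm{\nu - \nu'} := \sup_B \abs{\nu(B) - \nu'(B)}$, and we identify probability densities with the corresponding measures.

\subsection{Gradient Estimates}

Let $L = \Delta_g + \nabla \log \Psi \cdot \nabla$ and $P_t = e^{tL}$. Denote by $h_t(x,y)$ the kernel of $P_t$ with respect to $\mu$, and by $(X_t)$ the diffusion generated by $L$. Put:
\[
c(t) := 2 \int_0^t e^{-2Kr} dr \in [t,2t] ~,~ \Var_{t,x}(u) := P_t(u^2)(x) - (P_t u(x))^2 .
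\]
We use two standard consequences of $\CD(-K,\infty)$. The first is:
\begin{equation} \label{eq:grad}
\abs{\nabla P_t F} \leq e^{Kt} P_t \abs{\nabla F} .
\end{equation}
This holds for smooth $F$ with values in a Hilbert space, $\abs{\nabla F}$ being the Hilbert--Schmidt norm. Indeed, $dP_t F = \E [ dF \circ W_t ]$, where the damped parallel transport $W_t$ has norm at most $e^{Kt}$ (see \cite{Wang}). The second is the reverse logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL}, for bounded $f \geq 0$:
\begin{equation} \label{eq:RLS}
\frac{c(t)}{2} \frac{\abs{\nabla P_t f}^2}{P_t f} \leq P_t (f \log f) - P_t f \log P_t f .
\end{equation}

For smooth $u$ and $0 < s \leq t$, we have:
\[
\Var_{s,x}(P_{t-s} u) = 2 \int_0^s P_r \abs{\nabla P_{t-r} u}^2(x) \, dr .
\]
By (\ref{eq:grad}), the integrand multiplied by $e^{2Kr}$ is non-decreasing in $r$. Hence:
\begin{equation} \label{eq:var-monotone}
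s \mapsto \Var_{s,x}(P_{t-s} u) / c(s) \; \text{ is non-decreasing on $(0,t]$},
\end{equation}
and:
\begin{equation} \label{eq:Poincare}
c(t) \abs{\nabla P_t u}^2(x) \leq \Var_{t,x}(u) \leq c(t) e^{2Kt} P_t \abs{\nabla u}^2(x) .
\end{equation}
The left inequality extends to bounded measurable $u$. By summing over coordinates, both extend to Hilbert-valued functions.

\subsection{Fisher Matrices}

Let $\bar h_t(x,y) := \frac{1}{\abs{G}} \sum_{\gamma \in G} h_t(\gamma x,y)$. This is a probability density in $y$, is $G$-invariant in each variable, and solves the heat equation in $(t,x)$. Gradients of kernels are always taken in $x$.

\begin{defn*}[Fisher matrices]
Define quadratic forms on $T_x \hat M$ by:
\[
A_t(x) := c(t) \int \frac{\nabla h_t \otimes \nabla h_t}{h_t} \, d\mu(y) ~,~
\bar A_t(x) := c(t) \int \frac{\nabla \bar h_t \otimes \nabla \bar h_t}{\bar h_t} \, d\mu(y) .
\]
Their traces are denoted by $a_t(x)$ and $\bar a_t(x)$.
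\end{defn*}

Since $\partial_v P_t u(x)$ is the covariance of $u$ and $\partial_v \log h_t(x,\cdot)$ under $h_t(x,\cdot)$, the Cauchy--Schwarz inequality gives:
\begin{equation} \label{eq:dual}
A_t(x)(v,v) = c(t) \sup_u \frac{(\partial_v P_t u(x))^2}{\Var_{t,x}(u)} .
\end{equation}
The same formula holds for $\bar A_t$, with the supremum restricted to $G$-invariant $u$. In both cases it makes no difference whether $u$ ranges over smooth or over bounded measurable functions.

\begin{lem} \label{lem:Fisher}
\hfill
\begin{enumerate}
\item $0 \leq \bar A_t \leq A_t \leq \Id$. At every point, $A_t$ and $\bar A_t$ are non-increasing in $t$.
\item If $s,t \leq T/2$, then $\bar a_T \leq P_t \bar a_s + C n t / T$.
\item $\int \abs{\nabla \log h_t}^4 h_t \, d\mu(y) \leq 16 n^2 / c(t)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The inequalities follow from (\ref{eq:dual}) and (\ref{eq:Poincare}). For monotonicity, let $s \leq t$, and given a test function $u$ at time $t$, use $P_{t-s} u$ at time $s$. The numerator in (\ref{eq:dual}) is unchanged, (\ref{eq:var-monotone}) compares the denominators, and $G$-invariance is preserved.

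(2) By (\ref{eq:grad}) and Cauchy--Schwarz, $\abs{\nabla P_t f}^2 / P_t f \leq e^{2Kt} P_t ( \abs{\nabla f}^2 / f)$. Apply this to $f = \bar h_{T-t}(\cdot,y)$ and integrate in $y$:
\[
\bar a_T \leq e^{2Kt} \frac{c(T)}{c(T-t)} P_t \bar a_{T-t} .
\]
The prefactor is at most $1 + Ct/T$, because $c$ is concave and $2K \leq 1/T$. Also, $\bar a_{T-t} \leq \bar a_s \leq n$.

(3) Fix a unit vector $v$, and let $\beta$ be the probability of $B = \set{ \partial_v \log h_t(x,\cdot) > r}$ under $h_t(x,\cdot)$, where $r>0$. Then $\partial_v P_t 1_B(x) \geq r \beta$, so (\ref{eq:RLS}) yields $\beta \leq \exp(-c(t) r^2/2)$. The same holds for $-v$. Thus $\partial_v \log h_t$ has fourth moment at most $16/c(t)^2$. Summing over an orthonormal basis with Cauchy--Schwarz proves the claim.
\end{proof}

\subsection{The Entropy of a Covering}

Define:
\[
\EE_t(x) := \int h_t \log \frac{h_t}{\bar h_t} \, d\mu(y) = \int h_t \log h_t \, d\mu(y) - \int \bar h_t \log \bar h_t \, d\mu(y) .
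\]
If $\xi$ is uniform in $G$ and $Y$ has conditional law $h_t(\xi x,\cdot)$, then $\EE_t(x)$ is the mutual information of $\xi$ and $Y$. In particular, $0 \leq \EE_t \leq \ell$.

\begin{lem} \label{lem:entropy}
\hfill
\begin{enumerate}
\item $(\partial_t - L) \EE_t = - (a_t - \bar a_t)/c(t) \leq 0$.
\item $\EE_t(x)$ is non-increasing in $t$, and $\EE_T \leq P_t \EE_s$ whenever $s+t \leq T$.
\item $\EE_t \to \ell$ uniformly as $t \to 0$.
\item If $X_0 = x$ and $t \leq T/2$, then $\E \norm{h_{T-t}(X_t,\cdot) - h_T(x,\cdot)} \leq \sqrt{n t / T}$.
\end{enumerate}
\end{lem}
\begin{proof}
For a positive solution $f$ of the heat equation, $(\partial_t - L)(f \log f) = - \abs{\nabla f}^2/f$. This gives (1).

Applying a Markov kernel does not increase relative entropy, so $\EE_t(x)$ is non-increasing. Together with (1), this gives $\EE_T \leq P_t \EE_{T-t} \leq P_t \EE_s$, proving (2).

The points of each orbit are uniformly separated, as the action is free. So for small $t$ one can recover $\xi$ from $Y$ with uniformly small error probability, and (3) follows from Fano's inequality.

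For (4), put $S_r(x) = \int h_r \log h_r \, d\mu(y)$. The expected relative entropy of $h_{T-t}(X_t,\cdot)$ with respect to $h_T(x,\cdot)$ equals:
\[
P_t S_{T-t}(x) - S_T(x) = \int_{T-t}^T \frac{P_{T-r} a_r(x)}{c(r)} \, dr \leq \frac{2 n t}{T} .
\]
Pinsker's inequality finishes the proof.
\end{proof}

\section{Coverings of Exponent $p$} \label{sec:exponent}

Let $p$ be a prime and $C_0$ a sufficiently large universal constant. Let $Q$ be the least power of $p$ with $Q \geq C_0 n$, and set:
\begin{equation} \label{eq:parameters}
\Lambda := Q^{90} ~,~ \lambda := 3 \log \Lambda ~,~ \eps := Q^{-8} .
\end{equation}
Note that $p \leq Q \leq C_0 n p$, and that $\lambda$ is an integer multiple of $\log p$. In this section we assume that:
\begin{equation} \label{eq:size}
G = \F_p^m ~,~ m \leq Q^2 ~,~ 1 + \ell \leq Q^2 .
\end{equation}

\subsection{Rounding the Entropy}

Given $x$ and $T$, put $\abs{\gamma}_{x,T} := \norm{h_T(\gamma x,\cdot) - h_T(x,\cdot)}$. Since the heat kernel is equivariant, this is a subadditive function on $G$. Let $j_T(x)$ be the codimension of the subspace:
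\[
H := \text{span} \set{ \gamma \in G \; ; \; \abs{\gamma}_{x,T} \leq Q^{-6} } .
\]

\begin{prop} \label{prop:round}
For all $x$ and $T$:
\[
\EE_T(x) - Q^{-1} \leq j_T(x) \log p \leq \EE_{T/\Lambda^3}(x) + Q^{-1} .
\]
\end{prop}
\begin{proof}
Write $j = j_T(x)$ and $h = h_T(x,\cdot)$, and let $h^H$ be the average of $h_T(\gamma x,\cdot)$ over $\gamma \in H$. Choosing a basis of $H$ from its defining generators, we see that $\abs{\gamma}_{x,T} \leq m p Q^{-6} \leq Q^{-3}$ on $H$. Hence $\norm{h - h^H} \leq Q^{-3}$. We also have $h^H \leq p^j \bar h_T(x,\cdot)$ and $h \leq \abs{G} h^H$. Since $r \log r \leq (r-1)(1+\ell)$ for $1 \leq r \leq \abs{G}$, it follows that:
\[
\EE_T(x) \leq j \log p + \int h \log \frac{h}{h^H} \, d\mu \leq j \log p + (1+\ell) \norm{h - h^H} \leq j \log p + Q^{-1} .
\]

For the other inequality let $t = T/\Lambda^3$, let $\xi$ be uniform in $G$, and let $Y$ have conditional law $h_t(\xi x,\cdot)$. Let $\hat \xi = \hat \xi(Y)$ minimize $\gamma \mapsto \norm{h_{T-t}(Y,\cdot) - h_T(\gamma x,\cdot)}$. Then:
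\[
\vert \hat \xi - \xi \vert_{x,T} \leq 2 \norm{h_{T-t}(Y,\cdot) - h_T(\xi x,\cdot)} .
\]
By Lemma \ref{lem:entropy} (4) and Markov's inequality, the probability $\pi$ that $\hat \xi - \xi \notin H$ is at most $2 Q^6 \sqrt{n/\Lambda^3} \leq Q^{-10}$. Fano's inequality for $\xi \bmod H$ now gives:
\[
\EE_t(x) \geq j \log p - 2 \sqrt{\pi} - \pi \ell \geq j \log p - Q^{-1} . \qedhere
\]
\end{proof}

\subsection{A Martingale Estimate}

The next lemma says that a martingale moving at a nearly constant speed rarely comes within a few steps of the origin.

\begin{lem} \label{lem:martingale}
Let $s>0$, let $J \geq 1$ be an integer, and put $b = Js$. Let $(Z_t)_{t \in [0,b]}$ be a continuous Hilbert-valued martingale whose scalar quadratic variation satisfies $d\langle Z \rangle_t \leq 2 g_t^2 dt$. Assume that $(g_t)$ is a bounded continuous non-negative submartingale, with $g_0$ deterministic. Set $\delta_i := \vert Z_{(i+1)s} - Z_{is} \vert$. Then:
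\[
\frac{1}{b} \sum_{i=0}^{J-1} \E \left[ \delta_i^2 \, 1_{\set{\abs{Z_{is}} \leq p \delta_i}} \right] \leq 8 \left( \E g_b^2 - g_0^2 \right) + C p J^{-1/3} \, \E g_b^2 .
\]
\end{lem}
\begin{proof}
Put $\kappa^2 = \E g_b^2$, which we may assume is positive, and $\beta = \kappa \sqrt{s} J^{1/6}$. We treat long and short steps separately.

\emph{Steps with $\delta_i > \beta$.} Write $Z - Z_0 = Z' + Z''$ with $dZ' = \min(1,g_0/g_t) \, dZ$, the coefficient being $1$ where $g_t=0$. Then:
\[
d\langle Z' \rangle \leq 2 g_0^2 \, dt ~,~ d\langle Z'' \rangle \leq 2 (g_t - g_0)_+^2 \, dt .
\]
Since $\E g_t \geq g_0 \geq 0$, we have $\E (g_t - g_0)^2 \leq \E g_t^2 - g_0^2 \leq \kappa^2 - g_0^2$. Let $\delta_i'$ and $\delta_i''$ be the lengths of the steps of $Z'$ and $Z''$. One of them is at least $\delta_i/2$, so:
\[
\delta_i^2 \, 1_{\set{\delta_i > \beta}} \leq 4 (\delta_i'')^2 + 16 (\delta_i')^4 / \beta^2 .
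\]
By the Burkholder--Davis--Gundy inequality, $\E (\delta_i')^4 \leq C s^2 \kappa^4$. The long steps therefore contribute at most $8 b (\kappa^2 - g_0^2) + C b \kappa^2 J^{-1/3}$ to the sum.

\emph{Steps with $\delta_i \leq \beta$ and $\abs{Z_{is}} \leq p \delta_i$.} The function $\psi(z) = (\abs{z}^2 + p^2 \beta^2)^{1/2}$ is convex and $1$-Lipschitz, and $\nabla^2 \psi \geq \Id / (C p \beta)$ on the ball $\abs{z} \leq 2 p \beta$. Thus the quantity:
\[
\psi(Z_{(i+1)s}) - \psi(Z_{is}) - \nabla \psi(Z_{is}) \cdot (Z_{(i+1)s} - Z_{is})
\]
is always non-negative, and is at least $\delta_i^2/(C p \beta)$ for the steps under consideration. Its linear term has mean zero. Summing over $i$, these steps contribute at most:
\[
C p \beta \, \E \abs{Z_b - Z_0} \leq C p \beta \sqrt{2b} \, \kappa \leq C p b \kappa^2 J^{-1/3} . \qedhere
\]
\end{proof}

\subsection{Directions Descend to the Base}

Let $d_T(x)$ be the number of eigenvalues of $A_T(x)$ which are at least $Q^{-10}$. Since $A_T \leq \Id$, we have:
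\begin{equation} \label{eq:a-d}
\bar a_T \leq a_T \leq d_T + \eps .
\end{equation}
For $\tau>0$, let $\nu_{x,\tau} := \frac{1}{\tau} \int_0^\tau \delta_x P_t \, dt$ be the law of the diffusion started at $x$, observed at a uniform time in $[0,\tau]$.

\begin{prop} \label{prop:descend}
For all $x$ and $T$:
\[
\int \left( d_T - \bar a_{T/\Lambda^3} \right)_+ d\nu_{x,T/\Lambda} \leq \eps .
\]
\end{prop}
\begin{proof}
Set $\tau = T/\Lambda$, $b = T/\Lambda^2$, $s = T/\Lambda^3$ and $\alpha = Q^{-5}$.

\medskip
\noindent \textbf{Step 1: an equivariant solution of the heat equation.}
Let $\HH = L^2(\mu;\mathbb{C})$, with the real part of the usual inner product, and define $\Phi_t : \hat M \to \HH$ by $\Phi_t(y) := \sqrt{h_t(y,\cdot)}$. This map is $G$-equivariant, and the Gram matrix of its differential is $A_t/(4 c(t))$. Moreover:
\[
(\partial_t - L) \Phi_t = R_t := \frac{1}{4} \abs{\nabla \log h_t}^2 \sqrt{h_t} .
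\]
By Lemma \ref{lem:Fisher} (3), $\abs{R_t}_{\HH} \leq 2n/T$ for $t \geq T/2$. For $0 \leq r \leq 2\tau$ define:
\[
F_r := 2 \sqrt{c(T)} \, P_r \Phi_{T-2\tau} .
\]
By (\ref{eq:grad}), $\abs{\nabla F_r}^2 \leq C n$. Duhamel's formula and the left inequality in (\ref{eq:Poincare}) give:
\[
\abs{ \nabla F_r - 2 \sqrt{c(T)} \, \nabla \Phi_{T-2\tau+r} } \leq 2 \sqrt{2T} \int_0^{2\tau} \frac{2n}{T \sqrt{t}} \, dt = \frac{16 n}{\sqrt{\Lambda}} \leq \frac{\alpha}{2} .
\]
For $t \leq T$, the Gram matrix of $2 \sqrt{c(T)} \, d\Phi_t$ is $\frac{c(T)}{c(t)} A_t \geq A_T$. Consequently, \emph{at every point $y$, the differential of $F_r$ has at least $d_T(y)$ singular values which are $\geq \alpha/2$.}

Decompose $\HH$ orthogonally according to the characters $\chi$ of $G$, and write $F_r = \sum_\chi F_r^\chi$. Each component solves the heat equation and satisfies $F_r^\chi(\gamma y) = \chi(\gamma) F_r^\chi(y)$, where $\chi(\gamma)^p = 1$.

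\medskip
\noindent \textbf{Step 2: a pointwise bound.}
Fix $y \in \hat M$ and $r \in [s,2\tau]$, and let $Y$ have law $h_s(y,\cdot)$. Put $\delta_\chi := \vert F^\chi_{r-s}(Y) - F^\chi_r(y) \vert$, and define $e,z \geq 0$ by:
\begin{align*}
e(y,r)^2 &:= \frac{1}{c(s)} \sum_\chi \E \left[ \delta_\chi^2 \, 1_{\set{\vert F_r^\chi(y) \vert \leq p \delta_\chi}} \right] , \\
z(y,r)^2 &:= e^{2Ks} P_s \abs{\nabla F_{r-s}}^2(y) - \abs{\nabla F_r}^2(y) .
\end{align*}
The second expression is non-negative by (\ref{eq:grad}), and the first is at most $Cn$ by (\ref{eq:Poincare}). We claim that:
\begin{equation} \label{eq:pointwise}
\left( d_T(y) - \bar a_s(y) \right)_+ \leq \frac{16 n}{\alpha} \left( e(y,r) + z(y,r) \right) .
\end{equation}

For $y' \in \hat M$, consider the finite set $\set{ \omega F^\chi_{r-s}(y') \; ; \; \omega^p = 1}$, which depends only on the orbit of $y'$. Let $\tilde F^\chi(y')$ be its point nearest to $F_r^\chi(y)$, or the average of such points if there are several. Then $\tilde F := \sum_\chi \tilde F^\chi$ is bounded, measurable and $G$-invariant.

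We always have $\vert \tilde F^\chi(Y) - F^\chi_{r-s}(Y) \vert \leq 2 \delta_\chi$. Suppose that $\vert F_r^\chi(y) \vert > p \delta_\chi$. Every root $\omega \neq 1$ satisfies $\abs{\omega-1} \geq 4/p$, so:
\[
\vert \omega F^\chi_{r-s}(Y) - F^\chi_r(y) \vert \geq \frac{4}{p} \vert F^\chi_r(y) \vert - \delta_\chi > \delta_\chi ,
\]
and in this case $\tilde F^\chi(Y) = F^\chi_{r-s}(Y)$. It follows that:
\begin{equation} \label{eq:close}
\E \vert \tilde F(Y) - F_{r-s}(Y) \vert^2 \leq 4 c(s) e^2 .
\end{equation}

Now let $v \in T_y \hat M$ be a unit singular vector of $dF_r(y)$ with singular value $\sigma \geq \alpha/2$, and put $\theta = \partial_v F_r(y)/\sigma$. Consider the real-valued functions $u = F_{r-s} \cdot \theta$ and $w = \tilde F \cdot \theta$. Then $\nabla P_s u(y) = \sigma v$.

Complete $\theta$ to an orthonormal basis of $\HH$. The quantity $z^2$ is a sum over this basis of terms which are non-negative by (\ref{eq:grad}), so $e^{2Ks} P_s \abs{\nabla u}^2(y) \leq \sigma^2 + z^2$. From (\ref{eq:Poincare}), applied to $u$ and to $w-u$, and from (\ref{eq:close}), we get:
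\[
\sqrt{\Var_{s,y}(w)} \leq \sqrt{c(s)} \, (\sigma + z + 2e) ~,~ \partial_v P_s w(y) \geq \sigma - 2e .
\]
Since $w$ is $G$-invariant, it is a test function for $\bar A_s$ in (\ref{eq:dual}). Therefore:
\[
\bar A_s(y)(v,v) \geq \left( 1 - \frac{z+4e}{\sigma} \right)_+^2 \geq 1 - \frac{16}{\alpha} (e+z) .
\]
Summing over the $d_T(y)$ orthonormal vectors provided by Step 1 yields (\ref{eq:pointwise}).

\medskip
\noindent \textbf{Step 3: averaging along the diffusion.}
Start $(X_t)$ at $x$. For $0 \leq t \leq 2\tau$ set:
\[
Z^\chi_t := F^\chi_{2\tau-t}(X_t) ~,~ g^\chi_t := e^{Kt} \vert \nabla F^\chi_{2\tau-t} \vert(X_t) ~,~ \varphi(t) := \sum_\chi \E (g_t^\chi)^2 .
\]
Then $Z^\chi$ is a martingale with $d\langle Z^\chi \rangle \leq 2 (g^\chi)^2 dt$. By (\ref{eq:grad}), $g^\chi$ is a submartingale. In particular, $\varphi$ is non-decreasing, and it takes values in $[0,Cn]$.

Write $e_t = e(X_t,2\tau-t)$ and $z_t = z(X_t,2\tau-t)$. We have $\E z_t^2 \leq \varphi(t+s) - \varphi(t)$, and so:
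\[
\frac{1}{\tau} \int_0^\tau \E z_t^2 \, dt \leq \frac{C n s}{\tau} \leq \frac{Cn}{\Lambda} .
\]
Next, apply Lemma \ref{lem:martingale} with $J = \Lambda$ to each $Z^\chi$ on $[t,t+b]$, conditionally on the past up to time $t$. Sum over $\chi$ and take expectations, using $c(s) \geq s$:
\[
\frac{1}{\Lambda} \sum_{i=0}^{\Lambda-1} \E e_{t+is}^2 \leq 8 (\varphi(t+b) - \varphi(t)) + C p n \Lambda^{-1/3} .
\]
Average this over $t \in [0,\tau]$. Since $e^2 \leq Cn$, shifting time by at most $b$ changes the average of $\E e_t^2$ by at most $Cnb/\tau = Cn/\Lambda$. Hence:
\[
\frac{1}{\tau} \int_0^\tau \E e_t^2 \, dt \leq C p n \Lambda^{-1/3} .
\]
Combining these two estimates with (\ref{eq:pointwise}), we obtain:
\[
\int (d_T - \bar a_s)_+ \, d\nu_{x,\tau} \leq C n^{3/2} p^{1/2} \alpha^{-1} \Lambda^{-1/6} = C n^{3/2} p^{1/2} Q^{-10} \leq Q^{-8} .
\]
The last inequality holds because $p \leq Q$, $n \leq Q/C_0$ and $C_0$ is large.
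\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

For $N \in [n,\infty]$, the hypothesis implies $\CD(-K,\infty)$ with $K = \max(-\rho,0)$. We keep the parameters (\ref{eq:parameters}), and show that $\dim H^1(M;\F_p) \leq \lambda n / \log p$. This suffices, since $\lambda = 270 \log Q$ and $Q \leq C_0 n p$.

Suppose otherwise. The number $\lambda n/\log p$ is an integer, so $M$ has a connected regular covering $\hat M$ with deck group $G = \F_p^m$, where:
\begin{equation} \label{eq:ell}
\ell = m \log p = \lambda n + \log p .
\end{equation}
For large $C_0$, condition (\ref{eq:size}) holds and $\lambda \leq Q/3$. Equip $\hat M$ with the lifted metric and the normalized lifted measure. Put $t_* := Q^{12} D^2$. By assumption $K t_* \leq 1/2$, so Sections \ref{sec:Fisher} and \ref{sec:exponent} apply at all times up to $t_*$.

\begin{defn*}[Admissible pairs]
A probability measure $\nu$ on $\hat M$ and a time $t_0 \in (0,t_*]$ form an admissible pair if:
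\begin{enumerate}
\item $\norm{\nu P_t - \nu} \leq t/(\Lambda t_0)$ for all $t>0$;
\item $\int ( \lambda \bar a_{t_0} - \EE_{t_0} ) \, d\nu \geq -\frac{1}{10}$.
\end{enumerate}
\end{defn*}

\begin{lem} \label{lem:start}
The pair $(\mu,t_*)$ is admissible.
\end{lem}
\begin{proof}
Condition (1) holds since $\mu$ is stationary. For every $x$, the deck group is generated by the elements with $d(x,\gamma x) \leq 2D$. Applying (\ref{eq:Poincare}) to indicator functions, each of them satisfies $\abs{\gamma}_{x,t_*} \leq D/\sqrt{t_*} = Q^{-6}$. Thus $j_{t_*} \equiv 0$, and Proposition \ref{prop:round} gives $\EE_{t_*} \leq Q^{-1}$.
\end{proof}

\begin{prop} \label{prop:step}
If $(\nu,t_0)$ is admissible, then there is an admissible pair $(\nu',t_0')$ with $t_0' \leq t_0/\Lambda^8$.
\end{prop}
\begin{proof}
Write $\av{f} = \int f d\nu$. If $0 \leq f \leq B$, then condition (1) gives:
\begin{equation} \label{eq:stationary}
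\abs{ \av{P_t f} - \av{f} } \leq \frac{B t}{\Lambda t_0} \;\;\; \forall t>0 .
\end{equation}

\medskip
\noindent \textbf{Step 1: entropy is paid for by new directions.}
Let $t \leq t_0$. Integrating Proposition \ref{prop:descend} against $\nu$ and using (\ref{eq:stationary}), we find:
\begin{equation} \label{eq:descend-nu}
\av{ ( d_t - \bar a_{t/\Lambda^3} )_+ } \leq \eps + \frac{n}{\Lambda} \leq 2 \eps .
\end{equation}
By (\ref{eq:a-d}), it follows that $\av{a_t} \leq \av{\bar a_{t/\Lambda^3}} + 3 \eps$. Differentiating (\ref{eq:stationary}) at time zero shows that $\abs{\av{L \EE_t}} \leq \ell/(\Lambda t_0)$. Since $c(t) \geq t$ and $a_t \geq \bar a_t$, Lemma \ref{lem:entropy} (1) now yields:
\[
- \frac{d}{dt} \av{\EE_t} \leq \frac{ \av{\bar a_{t/\Lambda^3} - \bar a_t} + 3 \eps }{t} + \frac{\ell}{\Lambda t_0} .
\]
For a non-increasing function $f$ and $t_1 \leq t_0$, we have:
\[
\int_{t_1}^{t_0} \left( f(t/\Lambda^3) - f(t) \right) \frac{dt}{t} = \int_{t_1/\Lambda^3}^{t_1} f \, \frac{dt}{t} - \int_{t_0/\Lambda^3}^{t_0} f \, \frac{dt}{t} \leq \lambda \left( f(t_1/\Lambda^3) - f(t_0) \right) .
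\]
Apply this to $f(t) = \av{\bar a_t}$ and use condition (2). For every $t_1 \leq t_0$, we obtain:
\begin{equation} \label{eq:budget}
\av{ \lambda \bar a_{t_1/\Lambda^3} - \EE_{t_1} } \geq - \frac{1}{10} - 3 \eps \log \frac{t_0}{t_1} - \frac{\ell}{\Lambda} .
\end{equation}

\medskip
\noindent \textbf{Step 2: a range of scales on which the entropy barely changes.}
The function $t \mapsto \av{\EE_t}$ is monotone with values in $[0,Q^2]$. So there is an integer $0 \leq i \leq Q^5$ for which $t_1 := t_0 \Lambda^{-8i}$ and $t_0' := t_1 \Lambda^{-8}$ satisfy:
\begin{equation} \label{eq:quiet}
\av{ \EE_{t_0'} - \EE_{t_1} } \leq Q^{-3} .
\end{equation}
Note that $\log(t_0/t_1) \leq 8 Q^5 \log \Lambda \leq Q^6$. Put $T := t_1/\Lambda^3$ and $s := t_1/\Lambda^6$, and define:
\[
W(y) := \lambda \, d_T(y) - j_{t_1}(y) \log p .
\]
This function takes values in $(\log p) \mathbb{Z}$ and is at most $\lambda n \leq Q^2$. By (\ref{eq:a-d}) and Proposition \ref{prop:round}:
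\[
W \geq \lambda \bar a_T - \lambda \eps - \EE_T - Q^{-1} .
\]
Since $\EE_T \leq \EE_{t_0'}$, the estimates (\ref{eq:budget}) and (\ref{eq:quiet}) imply:
\begin{equation} \label{eq:W}
\av{W} \geq - \frac{1}{10} - C Q^{-1} \geq - \frac{1}{5} .
\end{equation}

\medskip
\noindent \textbf{Step 3: choosing a point.}
Let $\nu_y := \nu_{y,\Lambda t_0'}$. As a time average, it satisfies $\norm{\nu_y P_t - \nu_y} \leq t/(\Lambda t_0')$, which is condition (1) for $t_0'$. Define:
\[
U(y) := \lambda \left( d_T(y) - \bar a_s(y) \right)_+ + \left( \int \EE_{t_0'} \, d\nu_y - \EE_{t_1}(y) \right) .
\]
Both terms are non-negative, the second by Lemma \ref{lem:entropy} (2). By (\ref{eq:descend-nu}), (\ref{eq:stationary}) and (\ref{eq:quiet}):
\[
\av{U} \leq 2 \lambda \eps + \frac{\ell}{\Lambda} + Q^{-3} \leq 2 Q^{-3} .
\]
Thus $\nu \set{U > 1/20} \leq 40 Q^{-3}$.

If $W$ were negative everywhere on $\set{U \leq 1/20}$, it would be at most $-\log 2$ there. We would then have:
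\[
\av{W} \leq - (1 - 40 Q^{-3}) \log 2 + 40 Q^{-1} ,
\]
contradicting (\ref{eq:W}). So there is a point $y$ with $U(y) \leq 1/20$ and $W(y) \geq 0$.

Since $\Lambda t_0' = s/\Lambda$, Lemma \ref{lem:Fisher} (2) gives $\int \bar a_{t_0'} \, d\nu_y \geq \bar a_s(y) - Cn/\Lambda$. Using also the first inequality of Proposition \ref{prop:round}, we conclude that:
\begin{align*}
\int ( \lambda \bar a_{t_0'} - \EE_{t_0'} ) \, d\nu_y & \geq \lambda \, d_T(y) - \EE_{t_1}(y) - U(y) - \frac{C n \lambda}{\Lambda} \\
& \geq W(y) - Q^{-1} - \frac{1}{20} - \frac{C n \lambda}{\Lambda} \geq - \frac{1}{10} .
\end{align*}
Hence $(\nu_y,t_0')$ is admissible.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:start} and Proposition \ref{prop:step}, there are admissible pairs with arbitrarily small $t_0$. We have $\bar a_{t_0} \leq n$, while $\EE_{t_0} \to \ell$ uniformly by Lemma \ref{lem:entropy} (3). Condition (2) therefore gives $\ell \leq \lambda n + \frac{1}{10}$, which contradicts (\ref{eq:ell}).
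\end{proof}

\section{Generators of the Fundamental Group} \label{sec:generators}

We use the following known results.
\begin{enumerate}
\item (Lichnerowicz \cite{Lich}, see \cite[Section 6]{WW}.) If $(M^n,g,\mu)$ is closed and satisfies $\CD(0,\infty)$, then $\pi_1(M)$ has a finite-index subgroup isomorphic to $\mathbb{Z}^k$ with $k \leq n$.
\item (Kapovitch--Wilking \cite{KW}.) If $M^n$ is closed and has almost non-negative Ricci curvature, then $\pi_1(M)$ has a finite-index nilpotent subgroup admitting a normal series of length at most $n$ with cyclic quotients.
\item (Guralnick \cite{Guralnick}, Lucchini \cite{Lucchini}.) If all Sylow subgroups of a finite group are generated by $r$ elements, then the group is generated by $r+1$ elements.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:generators}]
Both hypotheses pass to connected finite coverings. For the second, note that a $k$-sheeted covering has at most $2k$ times the diameter of its base. Theorem \ref{thm:main} therefore applies to every such covering and every prime $p$. Hence every finite-index subgroup $\Gamma'$ of $\Gamma := \pi_1(M)$ satisfies:
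\[
\dim \text{Hom}(\Gamma',\F_p) \leq r := \lfloor 270 \, n \, (1 + \log_2 (C_0 n)) \rfloor .
\]

By (1) or (2), after passing to a normal core, $\Gamma$ has a finite-index normal subgroup $\Gamma_0$ all of whose subgroups are generated by $n$ elements. Every $p$-subgroup $P$ of $\Gamma/\Gamma_0$ is a quotient of a finite-index subgroup of $\Gamma$, so $\dim \text{Hom}(P,\F_p) \leq r$. By Burnside's basis theorem, $P$ is generated by $r$ elements. By (3), every subgroup of $\Gamma/\Gamma_0$ is then generated by $r+1$ elements.

Finally, any subgroup of $\Gamma$ is an extension of a subgroup of $\Gamma/\Gamma_0$ by a subgroup of $\Gamma_0$. It is thus generated by $n + r + 1 \leq C n \log n$ elements.
\end{proof}

\section{Concluding Remarks} \label{sec:conclude}

\subsection{The Logarithm}

We do not know whether the factor $\log n$ can be removed for small primes, nor whether the exact analogue $\dim H^1(M;\F_p) \leq n$ of Bochner's inequality holds. The factor is the logarithm of the time lag in Proposition \ref{prop:descend}. Our method cannot make this lag independent of $n$: already on $\Real^n$, the map $y \mapsto \sqrt{h_T(y,\cdot)}$ is nearly affine along a Brownian path only for times much smaller than $T/n$.

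Some dependence of the lag on the exponent is necessary. For $\mathbb{Z}/2^k$ acting on a circle by rotations, the direction of the circle is detected on the covering, but not on the base, throughout a range of times whose logarithmic length is proportional to $k$.

\subsection{Negative Dimension} \label{subsec:negative}

The estimate (\ref{eq:grad}) is equivalent to $\CD(-K,\infty)$, so it is not available under $\CD(0,N)$ with $N<1$. This is why Remark \ref{rem:negative} involves a bound on the density. In that range the fundamental group of a closed manifold is still virtually abelian \cite{Wylie}, and the Heintze--Karcher inequality still holds \cite{Milman}. Whether Theorem \ref{thm:main} extends to it with no assumption on $\Psi$ is left open here.

\subsection{Open Manifolds}

The results of \cite{KW,Xu} also cover finitely generated subgroups of the fundamental group of an open manifold with $\Ric \geq 0$. We have treated only closed manifolds. Compactness was used to justify the heat-kernel calculus, to provide the initial pair in Lemma \ref{lem:start}, and for the uniformity in Lemma \ref{lem:entropy} (3). We expect the same bounds in the open case, but have not proved them.

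\begin{thebibliography}{99}

\bibitem{BE} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de probabilit\'es XIX}, Lecture Notes in Math. 1123, pages 177--206. Springer, 1985.

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{Bamler} R.~H. Bamler. Entropy and heat kernel bounds on a Ricci flow background. arXiv:2008.07093, 2020.

\bibitem{Bochner} S.~Bochner. Vector fields and Ricci curvature. \emph{Bull. Amer. Math. Soc.}, 52:776--797, 1946.

\bibitem{CMS} A.~Cucinotta, M.~Magnabosco and D.~Semola. New topological restrictions for spaces with nonnegative Ricci curvature. arXiv:2601.14231, 2026.

\bibitem{Gallot} S.~Gallot. A Sobolev inequality and some geometric applications. In \emph{Spectra of Riemannian manifolds}, pages 45--55. Kaigai, Tokyo, 1983.

\bibitem{GromovFlat} M.~Gromov. Almost flat manifolds. \emph{J. Differential Geom.}, 13:231--241, 1978.

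\bibitem{GromovBook} M.~Gromov. \emph{Metric structures for Riemannian and non-Riemannian spaces}. Birkh\"auser, 1999.

\bibitem{Guralnick} R.~M. Guralnick. On the number of generators of a finite group. \emph{Arch. Math.}, 53:521--523, 1989.

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem{KW} V.~Kapovitch and B.~Wilking. Structure of fundamental groups of manifolds with Ricci curvature bounded below. arXiv:1105.5955, 2011.

\bibitem{Lich} A.~Lichnerowicz. Vari\'et\'es riemanniennes \`a tenseur C non n\'egatif. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 271:A650--A653, 1970.

\bibitem{Lucchini} A.~Lucchini. A bound on the number of generators of a finite group. \emph{Arch. Math.}, 53:313--317, 1989.

\bibitem{Milman} E.~Milman. Beyond traditional Curvature-Dimension I: new model spaces for isoperimetric and concentration inequalities in negative dimension. \emph{Trans. Amer. Math. Soc.}, 369:3605--3637, 2017. arXiv:1409.4109.

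\bibitem{Wang} F.-Y. Wang. \emph{Analysis for diffusion processes on Riemannian manifolds}. World Scientific, 2014.

\bibitem{WW} G.~Wei and W.~Wylie. Comparison geometry for the Bakry--Emery Ricci tensor. \emph{J. Differential Geom.}, 83:377--405, 2009.

\bibitem{Wylie} W.~Wylie. A warped product version of the Cheeger--Gromoll splitting theorem. \emph{Trans. Amer. Math. Soc.}, 369:6661--6681, 2017.

\bibitem{Xu} G.~Xu. Local estimate of fundamental groups. \emph{Adv. Math.}, 352:158--230, 2019.

\end{thebibliography}

\end{document}
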